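\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sO}{\mathsf O}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\tr}{tr}

\title{\bf Nonlinear diffusion from white noise\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the uniformly parabolic equation $\partial_tu=\Delta\beta(u)$ can be started from white noise in the scaling-critical dimension four, without any smallness or weak-coupling assumption. For two instantly annihilating species with different diffusivities, the solution is self-similar and non-Gaussian, and it describes the long-time behaviour for short-range random data. Both facts follow from a renormalization theorem for fully nonlinear uniformly parabolic equations with a log-correlated initial datum, such as the planar Gaussian free field.
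\end{abstract}

\section{Introduction and main results}

Let $\beta:\R\to\R$ be Lipschitz, with $\beta(0)=0$ and $0<\lambda\le\beta'\le\Lambda$ a.e., and consider on $\R^d$ the equation\footnote{A subscript $t$ always means evaluation at time $t$. We write $y^\pm=\max\{\pm y,0\}$, $B(x,r)$ for the closed ball, $B_r=B(0,r)$, and $P_t=e^{t\Delta}$.}
\begin{equation}\label{eq}
\partial_tu=\Delta\beta(u)
\end{equation}
with a random initial datum $u_0$. The guiding example is
\begin{equation}\label{two}
\beta(u)=D_Au^+-D_Bu^- ,
\end{equation}
the two-phase Stefan problem without latent heat. Here $u^+$ and $u^-$ are the concentrations of two species which diffuse with coefficients $D_A$, $D_B$ and annihilate instantly. It is the fast reaction limit of $A+B\to\emptyset$, see \cite{Ev}.

Let $\xi$ be a vector-valued Gaussian white noise or a marked homogeneous Poisson process on $\R^d$, and let $\tau_x$ denote the shifts. We call a measurable field $u_0(x)=\Theta(\tau_x\xi)$ \emph{admissible} if it is centred, $u_0(x)$ depends only on the restriction of $\xi$ to $B(x,1)$, and $\sup_{B_1}|u_0|$ has moments of all orders. The difference of two independent mollified Poisson processes of equal intensity is an example. Set $\sigma^2:=\int\E[u_0(0)u_0(x)]\,dx$. When $D_A=D_B=D$ the equation is linear, and the central limit theorem gives the law of Toussaint and Wilczek \cite{TW}:
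\begin{equation}\label{TW}
\lim_{t\to\infty}t^{d/4}\,\E[u_t^\pm(0)]=\sigma\,(2\pi)^{-1/2}(8\pi D)^{-d/4}.
\end{equation}
Its counterpart for annihilating random walks with equal jump rates and $d\le3$ is due to Bramson and Lebowitz \cite{BL}. The case $D_A\ne D_B$ was studied by non-rigorous renormalization group methods in \cite{LC}.

For \eqref{two}, the function $\eps^{-d/2}u_{t/\eps^2}(x/\eps)$ solves the same equation, and its initial datum tends in law to $\sigma W$, with $W$ a white noise. So the existence of the limit in \eqref{TW} leads to the question of whether \eqref{eq} can be started from $W$. Writing $u=\Delta w$, one obtains a special case of
\begin{equation}\label{F}
\partial_tw=F(D^2w),
\end{equation}
where $F$ is a function on symmetric matrices such that
\begin{equation}\label{ell}
F(0)=0,\qquad \lambda\tr M'\le F(M+M')-F(M)\le\Lambda\tr M'\quad\text{for }M'\ge0 .
\end{equation}
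If $d\le3$, then $\Delta^{-1}W$ is a continuous function, and the comparison principle for \eqref{F} answers the question. If $d=4$, it is a log-correlated distribution, each dyadic scale contributes an amount of order one, and this argument fails.

This is the scaling-critical case. The results we know for critical equations with random data \cite{GRZ,CD} or random potentials \cite{CSZ,DS} concern semilinear or linear equations whose coupling vanishes logarithmically with the mollification scale. No such attenuation is possible for \eqref{two} by reducing the noise, because $\beta$ is positively homogeneous. To our knowledge, the problem was open in dimension four for every pair $D_A\ne D_B$. We solve it for all of them.

Let $\varrho$ be a bounded probability density supported in $B_1$, and $\varrho_\eps:=\eps^{-d}\varrho(\cdot/\eps)$.

\begin{theorem}\label{T1}
Let $d=4$.
\begin{enumerate}
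\item[(i)] As $\eps\to0$, the solution of \eqref{eq} with datum $\varrho_\eps*W$ converges in probability, locally uniformly on $(0,\infty)\times\R^4$, to a solution $U$ which does not depend on $\varrho$. For $\phi\in C_c^\infty(\R^4)$, $\int U_t\phi\to W(\phi)$ in $L^2(\mathbb P)$ as $t\to0$.
\item[(ii)] Let $\beta$ be given by \eqref{two}. Then $U$ is stationary in space, the field $L^2U_{L^2t}(Lx)$ has the law of $U$ for every $L>0$, and
$$\mathsf c(D_A,D_B):=\E[U_1^+(0)]=\E[U_1^-(0)]\in(0,\infty).$$
If $D_A\ne D_B$, then $U_1$ is not a Gaussian field.
\item[(iii)] Suppose that $\beta$ has right derivative $D_A$ and left derivative $D_B$ at $0$, and let $u$ solve \eqref{eq} with an admissible datum. Then $\eps^{-2}u_{t/\eps^2}(x/\eps)$ converges in law, locally uniformly on $(0,\infty)\times\R^4$, to $\sigma U$ with $U$ as in {\rm(ii)}, and
$$\lim_{t\to\infty}t\,\E[u_t^\pm(0)]=\sigma\,\mathsf c(D_A,D_B).$$
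\end{enumerate}
\end{theorem}

The proof takes place at the level of \eqref{F} and works in any dimension. Set
$$\Gamma(x):=-(4\pi^2)^{-1}|x|^{-d/2}.$$
The log-correlated field $\Phi^0:=\Gamma*W$ is defined up to an additive constant, which we fix by $P_1\Phi^0(0)=0$. It is a multiple of the Gaussian free field if $d=2$, and $\Delta\Phi^0=W$ if $d=4$.

\begin{theorem}\label{T2}
Let $d\ge1$, let $F$ satisfy \eqref{ell}, and let $w^\eps$ solve \eqref{F} with datum $\varrho_\eps*\Phi^0$. There are deterministic constants $c_\eps$ such that $w^\eps-c_\eps$ converges in probability, locally uniformly on $(0,\infty)\times\R^d$, to a viscosity solution $w$ of \eqref{F} which does not depend on $\varrho$. For $\phi\in C_c^\infty(\R^d)$ with $\int\phi=0$, $\int w_t\phi\to\Phi^0(\phi)$ in $L^2(\mathbb P)$ as $t\to0$.
\end{theorem}

No convexity, smoothness or homogeneity of $F$ is required, and $\Lambda/\lambda$ is arbitrary. The renormalization cannot be omitted. For $d=4$ and $F=\beta\circ\tr$ with $\beta$ as in \eqref{two}, integrating $\partial_tw=\beta(u)$ and using Theorem \ref{T1}(iii) gives
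$$c_\eps=\big(2(D_A-D_B)\,\mathsf c(D_A,D_B)+o(1)\big)\log(1/\eps).$$
We do not treat \eqref{eq} for $d\ge5$. Nor do we treat annihilating random walks on $\mathbb Z^4$, for which a finite reaction rate is expected to survive the rescaling.

The proof has three steps. In Section \ref{sec:osc} we show that the difference of two solutions becomes nearly constant after many scales, provided that at each scale it is bounded and depends mostly on the nearby noise. In Section \ref{sec:smooth} we use this twice: first to obtain those bounds by an absorption argument, and then to show that smoothing the datum changes the solution essentially by a constant. Section \ref{sec:proof} passes to the limit. Two ingredients have clear predecessors. Combining a Pucci barrier with a concentration inequality, as in Lemma \ref{conc}, is the method of Feldman, Kim and Souganidis \cite{FKS} for random boundary data oscillating on one scale. Iterated improvement of oscillation is the classical route to an effective constant for periodic data, see e.g.\ \cite{KL}. Here there is neither periodicity nor a separation of scales.

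Throughout, we assume without loss of generality that $\lambda\le1\le\Lambda$, and we set
$$\kappa:=\frac{\lambda}{8\Lambda},\qquad p:=\frac d\kappa,\qquad N:=d+3 .$$
The norm of $L^q(\mathbb P)$ is $\|\cdot\|_q$. Positive constants $c,C$ may change from line to line. They depend on $d,\lambda,\Lambda$ and, from Section \ref{sec:smooth} on, also on $\|\sup_{B_1}|u_0|\|_p$. They do not otherwise depend on $F$.

\section{Decay of the oscillation between two solutions}\label{sec:osc}

By a \emph{stationary field} we mean a continuous random function of the form $g(x)=G(\tau_x\xi)$ with $\sup_{B_1}|g|\in L^p(\mathbb P)$. Its mean $\E g$ is a constant. For any functional $g$ of the noise, let $g^R$ be its value after $\xi$ has been resampled outside $B_R$. We measure the oscillation and the locality of a stationary field at scale $r$ by
$$\sO_r(g):=\Big\|\sup_{B_r}|g-\E g|\Big\|_p,\qquad \sL_r(g):=\sup_{R\ge4r}\frac Rr\Big\|\sup_{B_r}|g-g^R|\Big\|_p,$$
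and put $\sN_r:=\sO_r+\sL_r$. Let $S_t$ be the solution semigroup of \eqref{F}, in the viscosity sense, on continuous functions of polynomial growth.

\begin{theorem}\label{T3}
Let $K\ge2$, $n\ge1$ and $r_k=K^kr_0$. Let $f,f'$ be random continuous functions of polynomial growth such that
$$v_k:=S_{r_k^2-r_0^2}f-S_{r_k^2-r_0^2}f',\qquad 0\le k\le n,$$
are stationary fields with $\sN_{r_k}(v_k)\le A$. Then $\sO_{r_n}(v_n)\le C_K\,A\,n^{-c}$.
\end{theorem}

We first recall the deterministic facts that we use; see \cite{IS} and \cite[Appendix C]{Pe}. Let $\cM^+(M)$ and $\cM^-(M)$ be the supremum and the infimum of $\tr(aM)$ over symmetric matrices $\lambda I\le a\le\Lambda I$, and let $S^\pm_t$ be the corresponding semigroups. The comparison principle holds in the class of polynomial growth. The difference of two solutions of \eqref{F} is a subsolution for $\cM^+$ and a supersolution for $\cM^-$, so that
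\begin{equation}\label{dom}
S_t^-(f-f')\le S_tf-S_tf'\le S^+_t(f-f').
\end{equation}
All these semigroups commute with translations and with the addition of constants. Moreover $S_t^+$ is monotone and sublinear, $S_t^-f=-S_t^+(-f)$, and $S_t^+f\ge P_{\lambda t}f$.

Let $\alpha\in(0,1)$ be the exponent in the Krylov--Safonov interior H\"older estimate, and set
$$|f|_\ell:=\sup_{x\in\R^d}\frac{|f(x)|}{(1+|x|/\ell)^N},\qquad [f]_\ell:=\ell^\alpha\sup_{x\ne y\in B_\ell}\frac{|f(x)-f(y)|}{|x-y|^\alpha}.$$
For large $C_k$, the function $(\ell^2+C_kt+|x|^2)^{k/2}$ is a supersolution for $\cM^+$. Hence, for $0\le T\le\ell^2$,
\begin{equation}\label{lip}
S_T^+(1+|x|/\ell)^k\le C_k(1+|x|/\ell)^k,\qquad |S_Tf-S_Tf'|_\ell\le C|f-f'|_\ell .
\end{equation}
The Krylov--Safonov estimate on $(0,T]\times B_{2\ell}$ then gives
\begin{equation}\label{KS}
[S_Tf-S_Tf']_\ell\le C|f-f'|_\ell,\qquad \ell^2/2\le T\le\ell^2 .
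\end{equation}
These bounds apply in particular to $S^\pm$ and $P$. Finally, $t^{-4\kappa}\exp(-|x|^2/4\Lambda t)$ is a supersolution for $\cM^+$, since $4\kappa\le d\lambda/2\Lambda$. Starting it at $t=R^2$, we get
\begin{equation}\label{frost}
S_T^+f\le C(R^2/T)^{4\kappa}\qquad\text{if }0\le f\le1_{B(z,R)} .
\end{equation}

We also need three elementary probabilistic bounds. Let $\cZ_r:=(r/\sqrt d)\mathbb Z^d$. Bounding a supremum by a sum, we have for $\ell\ge r$, $q\in\{1,p\}$ and any random continuous $f$,
\begin{equation}\label{cells}
\begin{split}
\big\||f|_\ell\big\|_q^q&\le C\sum_{z\in\cZ_r}\Big(1+\frac{|z|}\ell\Big)^{-Nq}\,\E\sup_{B(z,r)}|f|^q\\
&\le C\Big(\frac\ell r\Big)^d\sup_z\E\sup_{B(z,r)}|f|^q .
\end{split}
\end{equation}
Next, a stationary field satisfies
\begin{equation}\label{shift}
\Big\|\sup_{B(z,r)}|g-g^R|\Big\|_p\le\frac{4r}R\,\sL_r(g)\qquad\text{if }R\ge8r,\ |z|\le R/2 .
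\end{equation}
To see this, compare both $g$ and $g^R$ with the value of $g$ on a third noise, which agrees with $\xi$ on $B(z,R/2)$ and is independent of everything else outside. Covering $B_\ell$ by balls of radius $r$ and using \eqref{shift}, we obtain
\begin{equation}\label{scale}
\sN_\ell(g)\le C\Big(\frac\ell r\Big)^\kappa\Big(\sO_r(g)+\frac r\ell\,\sL_r(g)\Big),\qquad\ell\ge2r .
\end{equation}

\subsection{Estimate of the extremal means}

For a stationary field $g$, the inequality $S^+_t\ge P_{\lambda t}$ shows that $\E S_T^+g$ is nondecreasing in $T$. We may therefore define
$$m^+(g):=\lim_{T\to\infty}\E S_T^+g,\qquad m^-(g):=-m^+(-g).$$
The functional $m^+$ is monotone and sublinear, $m^\pm(S^\pm_tg)=m^\pm(g)$, and $m^-(g)\le\E g\le m^+(g)$.

\begin{proposition}\label{eff}
Let $g$ be a stationary field. Then
\begin{equation}\label{eff1}
m^+(g)\le\E g+C\,\sN_r(g),
\end{equation}
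and, for $\ell\ge r$ and $\ell^2/2\le T\le\ell^2$,
\begin{equation}\label{eff2}
\Big\|\sup_{B_\ell}\big(S_T^+g-m^+(g)\big)^+\Big\|_p\le C(r/\ell)^\kappa\,\sN_r(g).
\end{equation}
\end{proposition}

The proof uses the following inequality of Boucheron, Bousquet, Lugosi and Massart \cite[Theorem 2]{BBLM}. Let $Z$ be an integrable function of finitely many independent variables $X=(X_i)$, and let $Z^{(i)}$ be its value after $X_i$ has been resampled. Then
\begin{equation}\label{BBLM}
\|(Z-\E Z)^+\|_p\le C\sqrt p\,\big\|\sqrt V\big\|_p,\qquad V:=\sum_i\E\big[\big((Z-Z^{(i)})^+\big)^2\,\big|\,X\big].
\end{equation}

\begin{lemma}\label{conc}
Let $\ell\ge r$, and let $\cS$ be a monotone sublinear functional on continuous functions of polynomial growth such that
$$\cS\big((1+|x|/\ell)^{2N}\big)\le C,\qquad \cS(f)\le C(R/\ell)^{8\kappa}\quad\text{whenever }0\le f\le1_{B(z,R)} .$$
For a stationary field $g$, the variable $Z=\cS(g-\E g)$ satisfies
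$$\|(Z-\E Z)^+\|_p\le C(r/\ell)^\kappa\,\sN_r(g).$$
In particular, for a bounded function $\phi$ supported in a ball of radius $\ell$,
\begin{equation}\label{lin}
\Big\|\int\phi\,(g-\E g)\Big\|_p\le C\ell^d\sup|\phi|\,(r/\ell)^\kappa\,\sN_r(g).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\E g=0$ and $\sN_r(g)=1$. Put $R=4\sqrt{r\ell}$. Take a continuous partition of unity $(\eta_z)_{z\in\cZ_r}$ with $\eta_z$ supported in $B(z,r)$, and define
$$\tilde g:=\sum_{z\in\cZ_r,\,|z|\le L}\eta_z\,\E\big[g\,\big|\,\xi|_{B(z,R)}\big],\qquad\tilde Z:=\cS(\tilde g).$$
By Jensen's inequality, the supremum over $B(z,r)$ of the distance between $g$ and the $z$-th conditional expectation has $L^p$ norm at most $r/R$. So, if $L$ is large enough, \eqref{cells} gives
$$\|Z-\tilde Z\|_p\le C\big\||g-\tilde g|_\ell\big\|_p\le C(\ell/r)^\kappa\,r/R\le C(r/\ell)^\kappa .$$

Partition $\R^d$ into cubes of side $R$ with centres $z_i$. Then $\tilde g$ depends on the restrictions of $\xi$ to finitely many cubes. Resampling the $i$-th one changes $\tilde g$ only in $B(z_i,CR)$, and $\Delta_i:=\sup|\tilde g-\tilde g^{(i)}|$ satisfies $\|\Delta_i\|_p\le C(R/r)^\kappa$. Let $\chi_i$ be a continuous cutoff equal to $1$ on that ball and supported in its double.

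Fix $\xi$. By the Hahn--Banach theorem there is a linear functional $\nu\le\cS$ with $\nu(\tilde g)=\cS(\tilde g)$, and $\nu$ is positive because $\cS$ is monotone. Thus
$$\tilde Z-\tilde Z^{(i)}\le\nu(\tilde g-\tilde g^{(i)})\le\nu(\chi_i)\Delta_i .$$
The assumptions on $\cS$ give $\nu(\chi_i)\le C(R/\ell)^{8\kappa}$ and $\sum_i\nu(\chi_i)(1+|z_i|/\ell)^{2N}\le C$. Hence the quantity $V$ associated with $\tilde Z$ obeys
$$V\le C(R/\ell)^{8\kappa}\max_i\,(1+|z_i|/\ell)^{-2N}\,\E[\Delta_i^2\,|\,\xi].$$
Raising this to the power $p/2$ and bounding the maximum by a sum, we find
$$\big\|\sqrt V\big\|_p\le C(R/\ell)^{4\kappa}(\ell/R)^\kappa(R/r)^\kappa\le C(r/\ell)^\kappa,$$
and \eqref{BBLM} proves the first claim. For \eqref{lin}, centre the ball at the origin and apply the first claim to $g$ and $-g$, with $\cS(f)=(\ell^d\sup|\phi|)^{-1}\int\phi^\pm f$. This is allowed since $8\kappa\le1\le d$.
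\end{proof}

\begin{proof}[Proof of Proposition \ref{eff}]
Assume again that $\E g=0$ and $\sN_r(g)=1$. Write $g_T=S_T^+g$ and
$$\omega(T):=\E\sup_{B_{\sqrt T}}|g_T-\E g_T| .$$
By \eqref{lip} and \eqref{cells}, $\omega(T)+|\E g_T|\le C$ for $r^2/2\le T\le2r^2$. Now let $T\ge r^2/2$ and $\ell=2\sqrt T$. Applying \eqref{lip}, \eqref{KS} and \eqref{cells} to $g_T-\E g_T$, we obtain
\begin{equation}\label{step}
|\E g_{4T}-\E g_T|+\E[g_{4T}]_\ell\le C\omega(T).
\end{equation}
By \eqref{lip} and \eqref{frost}, Lemma \ref{conc} applies to $\cS(f)=S^+_{4T}f(0)$. Since $\E|Z-\E Z|=2\E(Z-\E Z)^+$, it gives $\E|g_{4T}(x)-\E g_{4T}|\le C(r/\ell)^\kappa$, for every $x$ by stationarity. Using an $h\ell$-net of $B_\ell$ with $h\in(0,1)$, we conclude that
$$\omega(4T)\le Ch^\alpha\omega(T)+Ch^{-d}(r^2/T)^{\kappa/2}.$$
Choose $h$ with $Ch^\alpha\le1/4$ and iterate. This yields $\omega(T)\le C(r^2/T)^{\kappa/2}$ for all $T\ge r^2/2$. Summing \eqref{step} over $T=4^kr^2$ proves \eqref{eff1}.

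For $\ell$ and $T$ as in \eqref{eff2}, the variable $Z=\sup_{B_\ell}g_T$ satisfies
$$\E Z\le\E g_T+C\omega(T)\le m^+(g)+C(r/\ell)^\kappa .$$
It remains to apply Lemma \ref{conc} with $\cS(f)=\sup_{B_\ell}S_T^+f$.
\end{proof}

\subsection{Improvement of the gap $m^+-m^-$}

The next lemma says that a nonnegative local field with positive mean cannot be erased by the minimal flow $S^-$.

\begin{lemma}\label{pos}
There is $b=b(d,\lambda,\Lambda)\ge1$ with the following property. If $e\ge0$ is a stationary field with $\sN_r(e)\le1$, $\E[e]_r\le1$ and $\E e\ge\theta$ for some $\theta\in(0,1]$, then $m^-(e)\ge c\,\theta^b$.
\end{lemma}

\begin{proof}
Let $\delta=r(\theta/2)^{1/\alpha}$ and $\underline e(x):=\min_{B(x,\delta)}e$. The H\"older bound gives $\E\underline e\ge\theta/2$, and \eqref{scale} gives $\sN_r(\underline e)\le C\sN_{2r}(e)\le C$.

Consider $\psi(t,x)=t^{-a}q^3$, where $q=(1-|x|^2/t)^+$. A direct computation shows that
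$$t^{a+1}\big(\partial_t\psi-\cM^-(D^2\psi)\big)\le q\big(-aq^2+(3+6d\Lambda+24\lambda)q-24\lambda\big),$$
which is nonpositive for a large constant $a$. For every $y$ we have $e\ge\underline e(y)\,\delta^{2a}\psi(\delta^2,\cdot-y)$. By comparison, for $\ell\ge2r$,
$$S^-_{4\ell^2}e(x)\ge c(\delta/\ell)^{2a}\underline e(y)\qquad\text{if }|x-y|\le\ell .$$
Let $\chi$ be a smooth probability density supported in $B_1$, and $\zeta:=\chi_\ell*\underline e$ with $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. Averaging over $y$ and applying \eqref{eff1} to $-\zeta$, we get
\begin{equation}\label{zeta}
m^-(e)\ge c(\delta/\ell)^{2a}\,m^-(\zeta)\ge c(\delta/\ell)^{2a}\big(\theta/2-C\,\sN_\ell(\zeta)\big).
\end{equation}

By \eqref{lin}, both $\zeta(x)-\E\zeta$ and $\ell\nabla\zeta(x)$ have $L^p$ norm at most $C(r/\ell)^\kappa$. As $p>d$, Morrey's inequality gives $\sO_\ell(\zeta)\le C(r/\ell)^\kappa$. Furthermore
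$$\sup_{B_\ell}|\zeta-\zeta^R|\le C\ell^{-d}\int_{B_{2\ell}}|\underline e-\underline e^R|,$$
so \eqref{shift} gives $\sL_\ell(\zeta)\le Cr/\ell$. The lemma follows from \eqref{zeta} with $\ell=Cr\theta^{-1/\kappa}$ and $C$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Replacing $f,f',F$ by $f/A$, $f'/A$, $F(A\,\cdot)/A$, we may take $A=1$. Put
$$M_k=m^+(v_k),\qquad m_k=m^-(v_k),\qquad\theta_k=M_k-m_k .$$
By \eqref{eff1}, $0\le\theta_k\le C$. Fix $i<j$, and set $T=r_j^2-r_i^2$ and $h=K^{-\kappa(j-i)}$. By \eqref{dom}, $S_T^-v_i\le v_j\le S_T^+v_i$. Hence
$$m_i\le m_j\le\E v_j\le M_j\le M_i,$$
and \eqref{eff2}, applied to $v_i$ and $-v_i$, gives
\begin{equation}\label{trap}
\Big\|\sup_{B_{r_j}}(v_j-M_i)^+\Big\|_p+\Big\|\sup_{B_{r_j}}(m_i-v_j)^+\Big\|_p\le Ch .
\end{equation}
In particular,
\begin{equation}\label{Otheta}
\sO_{r_j}(v_j)\le\theta_i+Ch .
\end{equation}

We claim that
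\begin{equation}\label{gain}
c_K\,\theta_i^b\le\theta_i-\theta_j+Ch^{1/2}.
\end{equation}
Exchanging $f$ and $f'$ if necessary, we may assume that $\E v_j\le(M_i+m_i)/2$. Write
$$v_j=M_i-e+g,\qquad e=(M_i-v_j)^+,\quad g=(v_j-M_i)^+ .$$
Then $\E e\ge\theta_i/2$ and $\sN_{r_j}(e)\le2$. Also $\E[e]_{r_j}\le\E[v_j]_{r_j}\le C_K$, by \eqref{KS} and \eqref{cells} applied to $v_{j-1}-\E v_{j-1}$. Lemma \ref{pos}, applied to a fixed multiple of $e$, yields $m^-(e)\ge c_K\theta_i^b$.

On the other hand, $\sL_{r_j}(g)\le1$, and $\E g+\sO_{r_j}(g)\le Ch$ by \eqref{trap}. Using \eqref{scale} and \eqref{eff1} at the scale $2r_j/h$, we find $m^+(g)\le Ch^{1-\kappa}\le Ch^{1/2}$. Sublinearity gives $M_j\le M_i-m^-(e)+m^+(g)$. Together with $m_j\ge m_i$, this proves \eqref{gain}.

Let $k=\lfloor\sqrt n\rfloor$, and sum \eqref{gain} over $i=0,k,\dots,(k-1)k$ with $j=i+k$. Since $\theta$ is nonincreasing,
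$$c_K\,k\,\theta_{(k-1)k}^b\le\theta_0+Ck\,2^{-\kappa k/2}\le C .$$
The theorem now follows from \eqref{Otheta} with $i=(k-1)k$ and $j=n$.
\end{proof}

\section{Smoothing estimate for the initial datum}\label{sec:smooth}

Let $u_0$ be admissible. Splitting $\R^d$ into unit cubes, and these into finitely many independent families, we obtain from the Marcinkiewicz--Zygmund inequality
\begin{equation}\label{MZ}
\Big\|\int\phi\,u_0\Big\|_p\le C\|\phi\|_{L^2(\R^d)},
\end{equation}
which also defines the integral for all $\phi\in L^2(\R^d)$. Write $\Gamma=\Gamma_0+\Gamma_1$, with $\Gamma_0$ integrable and supported in $B_1$, and $\Gamma_1$ smooth. All derivatives of $\Gamma_1$ of positive order are square integrable. So $\Phi:=\Gamma*u_0$ is defined up to an additive constant, and it is continuous with polynomial growth.

For $s\in\{0\}\cup[1,\infty)$ and $t\ge s$, set
$$w_t^s:=S_{t-s}P_s\Phi,\qquad Y_t^s:=w^s_t-P_t\Phi .$$
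Thus $w^0$ solves \eqref{F} with datum $\Phi$, while $w^s$ follows the heat equation up to time $s$. The field $Y^s_t$ does not depend on the additive constant and is stationary.

\begin{proposition}\label{smooth}
For $s\in\{0\}\cup[1,\infty)$ and $t\ge\max\{s,1\}$,
\begin{equation}\label{apriori}
\sN_{\sqrt t}(Y_t^s)\le C .
\end{equation}
Moreover, for $t\ge s\ge1$,
\begin{equation}\label{forget}
\sO_{\sqrt t}(w_t^0-w_t^s)\le C\big(\log(2t/s)\big)^{-c}.
\end{equation}
\end{proposition}

We begin with the linear part, $\Psi_s:=P_s\Phi-P_s\Phi(0)$.

\begin{lemma}\label{psi}
Let $s\in\{0\}\cup[1,\infty)$, $r=\max\{1,\sqrt s\}$ and $R\ge4r$. Then
$$\big\||\Psi_s|_r\big\|_p\le C,\qquad\big\||\Psi_s-\Psi_s^R|_r\big\|_p\le Cr/R .$$
\end{lemma}

\begin{proof}
Let $s\ge1$. Since $|\nabla P_s\Gamma(x)|\le C(r+|x|)^{-d/2-1}$, \eqref{MZ} gives $\|\nabla\Psi_s(x)\|_p\le C/r$. Since $u_0=u_0^R$ on $B_{R-1}$, it also gives $\|\nabla(\Psi_s-\Psi_s^R)(x)\|_p\le C/R$ for $|x|\le R/2$. By Morrey's inequality, for $\ell\ge r$,
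\begin{equation}\label{morrey}
\Big\|\sup_{B_\ell}|\Psi_s|\Big\|_p\le C\frac\ell r,\qquad\Big\|\sup_{B_\ell}|\Psi_s-\Psi_s^R|\Big\|_p\le C\Big(\frac\ell r\Big)^2\frac rR .
\end{equation}
Indeed, the last norm is at most $C\ell/R$ if $\ell\le R/2$, and at most $C\ell/r$ in any case. Summing over $\ell=2^kr$ with weights $2^{-kN}$ proves the lemma for $s\ge1$.

For $s=0$, the same argument applies to the contribution of $\Gamma_1$. The contribution of $\Gamma_0$ comes from a stationary field which depends only on the noise within distance $2$, and so it satisfies \eqref{morrey} as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
\emph{Step 1: one change of scale.} Write $Y=Y^s$. Let $t=r^2\ge\max\{s,1\}$ and $T=K^2t$, with $K\ge2$. Then
$$Y_T=S_{T-t}(Y_t+\Psi_t)-P_{T-t}\Psi_t .$$
Subtracting $\E Y_t$ and using \eqref{lip}, \eqref{cells} and Lemma \ref{psi}, we get
\begin{equation}\label{recO}
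\sO_{Kr}(Y_T)\le C_K\big(\sO_r(Y_t)+1\big).
\end{equation}
Similarly, for $R\ge4Kr$,
$$\sup_{B_{Kr}}|Y_T-Y_T^R|\le C|Y_t-Y_t^R|_{Kr}+C_K|\Psi_t-\Psi_t^R|_r .$$
We estimate the first term by the sum in \eqref{cells}. For $|z|\le R/2$ we use \eqref{shift}, and for $|z|>R/2$ we use the trivial bound $2\sO_r(Y_t)$ and the decay of the weight. This gives
$$\big\||Y_t-Y_t^R|_{Kr}\big\|_p\le CK^\kappa\frac rR\,\sL_r(Y_t)+CK^\kappa\Big(\frac{Kr}R\Big)^{N-\kappa}\sO_r(Y_t).$$
After multiplication by $R/(Kr)$, the coefficient of $\sL_r(Y_t)$ is $CK^{\kappa-1}$. We fix $K=K(d,\lambda,\Lambda)$ so large that
\begin{equation}\label{recL}
\sL_{Kr}(Y_T)\le\tfrac12\sL_r(Y_t)+C\big(\sO_r(Y_t)+1\big).
\end{equation}

\emph{Step 2: proof of \eqref{apriori}.} Let $r_*=\max\{1,\sqrt s\}$, choose any $r_0\in[r_*,Kr_*]$, and put
$$r_k=K^kr_0,\qquad O_k=\sO_{r_k}\big(Y^s_{r_k^2}\big),\qquad L_k=\sL_{r_k}\big(Y^s_{r_k^2}\big).$$
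Since $Y^s_t=S_{t-s}\Psi_s-P_{t-s}\Psi_s$, Lemma \ref{psi} and \eqref{lip} give $O_0+L_0\le C$. Let $A_n:=1+\max_{k\le n}O_k$. From \eqref{recO} and \eqref{recL} we obtain, uniformly in $s$ and $r_0$,
\begin{equation}\label{crude}
O_k+L_k\le C^{k+1},\qquad\max_{k\le n}\,(O_k+L_k)\le CA_n .
\end{equation}

Let $1\le j\le n$ and $s'=r_{n-j}^2$. We apply Theorem \ref{T3} on the scales $r_{n-j},\dots,r_n$ to the difference $w^s-w^{s'}=Y^s-Y^{s'}$. Using the second bound of \eqref{crude} for $Y^s$ and the first for $Y^{s'}$, we may take $A=CA_n+C^{j+1}$. Therefore
$$O_n\le Cj^{-c}\big(CA_n+C^{j+1}\big)+C^{j+1}.$$
Fix $j$ so large that the coefficient of $A_n$ is at most $1/2$. Then $O_n\le A_n/2+C$ for $n\ge j$, and also for $n<j$ by \eqref{crude}. As $A_n$ is finite and nondecreasing, it follows that $A_n\le C$ for all $n$. By \eqref{crude} and the freedom in $r_0$, this proves \eqref{apriori}.

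\emph{Step 3: proof of \eqref{forget}.} Write $\sqrt t=K^nr_0$ with $n\ge0$ and $r_0\in[\sqrt s,K\sqrt s]$. If $n=0$, the claim follows from \eqref{apriori}. Otherwise \eqref{apriori} shows that Theorem \ref{T3} applies to $w^0-w^s$ with $A=C$, and $n\ge c\log(2t/s)$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{sec:proof}

For an admissible $u_0$, let $u_0^\eps:=\eps^{-d/2}u_0(\cdot/\eps)$. For each $\eps$, the field $\varrho_\eps*W$ is of this form, with $u_0$ the convolution of $\varrho$ with a white noise. Let $\Phi^\eps:=\Gamma*u_0^\eps$, normalized by $P_1\Phi^\eps(0)=0$. By the homogeneity of $\Gamma$, it equals $\Phi(\cdot/\eps)$ up to a constant. Given operators $F_\eps$ satisfying \eqref{ell}, with semigroups $S^\eps$, define for $0\le s<1$
$$w^{\eps,s}_t:=S^\eps_{t-s}P_s\Phi^\eps,\qquad\hat w^{\eps,s}:=w^{\eps,s}-\E\big[w_1^{\eps,s}(0)\big].$$
For $s>0$ we also allow $\eps=0$, with $\Phi^0=\Gamma*W$.

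Condition \eqref{ell} is invariant under parabolic rescaling, so Proposition \ref{smooth} applies. Fix $a\in(0,1)$. We use \eqref{forget} at time $a$, and then propagate the bound by \eqref{cells} and \eqref{lip}. This yields, for $0<\eps^2\le s\le a$,
\begin{equation}\label{unif}
\Big\|\sup_{a\le t\le1/a}\big|\hat w_t^{\eps,0}-\hat w_t^{\eps,s}\big|_1\Big\|_p\le C_a\big(\log(2a/s)\big)^{-c}.
\end{equation}
Taking $s=a$ and using Lemma \ref{psi}, we also get
\begin{equation}\label{bdd}
\Big\|\sup_{a\le t\le1/a}\big|\hat w_t^{\eps,0}\big|_1\Big\|_p\le C_a .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $u_0^\eps=\varrho_\eps*W$ and $F_\eps=F$ for all $\eps\ge0$. The fields $\Phi^\eps$ and $\varrho_\eps*\Phi^0$ differ by a random constant which tends to $0$ in $L^p$. It is therefore enough to consider $\hat w^{\eps,0}$, which corresponds to $c_\eps=\E[w_1^{\eps,0}(0)]$.

For fixed $s>0$, $\varrho_\eps*\nabla P_s\Gamma\to\nabla P_s\Gamma$ in $L^2(\R^d)$. As in Lemma \ref{psi}, it follows that $|P_s\Phi^\eps-P_s\Phi^0|_1\to0$ in $L^p$. By \eqref{lip}, $\hat w^{\eps,s}\to\hat w^{0,s}$ in the norm appearing in \eqref{unif}. Since $s$ is arbitrary, \eqref{unif} shows that $\hat w^{\eps,0}$ is Cauchy in this norm, for every $a$, and that its limit is
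\begin{equation}\label{limit}
w=\lim_{s\to0}\hat w^{0,s}.
\end{equation}
The right-hand side does not involve $\varrho$. By stability under locally uniform limits, $w$ is a viscosity solution.

Finally, let $\phi\in C_c^\infty$ have zero integral. By \eqref{apriori} and \eqref{lin},
$$\Big\|\int\phi\,\big(\hat w_t^{\eps,0}-P_t\Phi^\eps\big)\Big\|_p\le C_\phi\,t^{\kappa/2},\qquad\eps^2\le t\le1 .$$
Letting $\eps\to0$ and then $t\to0$ identifies the initial datum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Equation \eqref{eq} has the divergence form $\partial_tu=\operatorname{div}(\beta'(u)\nabla u)$. For a locally bounded datum of polynomial growth, truncation of the datum, Aronson's Gaussian bound and the Nash--Moser H\"older estimate \cite{Ar} provide a weak solution of polynomial growth. In dimension four $\Delta\Phi=u_0$, so
$$w_t:=\Phi+\int_0^t\beta(u_s)\,ds$$
satisfies $\Delta w=u$ and $\partial_tw=\beta(\Delta w)$. It belongs to $W^{2,1}_{q,{\rm loc}}$ for all $q<\infty$, and such strong solutions are viscosity solutions \cite{CKS}. Thus $w_t=S_t\Phi$ for $F=\beta\circ\tr$. In particular, $u$ is unique.

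For relatively compact open cylinders $Q'\Subset Q\Subset(0,\infty)\times\R^4$ and any constant $k$, we claim that
\begin{equation}\label{reg}
\|u\|_{C^{\alpha'}(Q')}+\|\nabla u\|_{L^2(Q')}\le C_{Q',Q}\sup_Q|w-k|,
\end{equation}
with $\alpha'>0$ depending only on $\lambda,\Lambda$. By the Nash--Moser and Caccioppoli estimates, it suffices to bound $u$ locally in $L^2$. Let $\eta\in C_c^\infty(Q)$ be a cutoff. Integration by parts gives
$$\lambda\int\eta^4u^2\le\int\eta^4\,\partial_tw\,\Delta w=\int2\eta^3\partial_t\eta\,|\nabla w|^2-\int4\eta^3\beta(u)\nabla\eta\cdot\nabla w,$$
so $\int\eta^4u^2\le C_\eta\int\eta^2|\nabla w|^2$. In addition,
$$\int\eta^2|\nabla w|^2=\frac12\int(w-k)^2\Delta(\eta^2)-\int\eta^2(w-k)u .$$
Young's inequality now proves \eqref{reg}.

Let $u^\eps=\Delta\hat w^{\eps,0}$. By \eqref{bdd} and \eqref{reg}, its local H\"older norms are bounded in $L^p(\mathbb P)$. If $\chi_h$ is a smooth spatial mollifier, then $u^\eps$ is locally within $O(h^{\alpha'})$ of $(\Delta\chi_h)*\hat w^{\eps,0}$ in $L^p(\mathbb P)$, uniformly in $\eps$. So locally uniform convergence of $\hat w^{\eps,0}$, in $L^p(\mathbb P)$ or in law, implies the same convergence of $u^\eps$.

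(i) This now follows from Theorem \ref{T2}, with $U=\Delta w$. For the initial datum, use the test function $\Delta\phi$.

(ii) Stationarity passes to the limit. The mean of $U$ vanishes, because $U_t-P_tW$ is the Laplacian of a stationary field. Since $\beta$ is positively homogeneous, $L^2U_{L^2t}(Lx)$ is the limit associated with the white noise $L^2W(L\,\cdot)$, which gives self-similarity. The constant $\mathsf c(D_A,D_B)$ is finite by \eqref{bdd} and \eqref{reg}. If it were zero, $U$ would vanish identically, contradicting the initial condition.

By \eqref{reg}, $\nabla U$ is locally square integrable. The chain rule for weak solutions gives
$$\partial_t(U^+)^2=D_A\Delta(U^+)^2-2D_A|\nabla U^+|^2,$$
and the same identity holds for $U^-$ with $D_B$. By self-similarity, $\E[U_t^\pm(0)^2]=k_\pm t^{-2}$ with $k_\pm\in(0,\infty)$. Taking expectations, we obtain for a.e.\ $t$
$$D_A\,\E\int_{[0,1]^4}|\nabla U_t^+|^2=k_+t^{-3},\qquad D_B\,\E\int_{[0,1]^4}|\nabla U_t^-|^2=k_-t^{-3}.$$
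If $U_1$ is Gaussian, then $U_t$ and $-U_t$ have the same law for every $t$. The two expectations then agree and $k_+=k_-$, so $D_A=D_B$.

(iii) The function $\eps^{-2}u_{t/\eps^2}(x/\eps)$ equals $\Delta\hat w^{\eps,0}$ for $F_\eps(M)=\eps^{-2}\beta(\eps^2\tr M)$. These operators converge locally uniformly to
$$F_0(M)=D_A(\tr M)^+-D_B(\tr M)^- .$$
By the central limit theorem for fields with finite range of dependence and by \eqref{MZ}, $\int\phi\,u_0^\eps\to\sigma W(\phi)$ in law for every $\phi\in L^2(\R^4)$. Fix $s>0$. The gradient bound in the proof of Lemma \ref{psi}, Morrey's inequality and \eqref{morrey} show that $P_s\Phi^\eps$ is tight for the norm $|\cdot|_1$. Hence $P_s\Phi^\eps\to\sigma P_s\Phi^0$ in law for this norm.

By the stability of viscosity solutions and the positive homogeneity of $F_0$, $w^{\eps,s}\to\sigma w^{0,s}$ in law, locally uniformly. The $L^p$ bounds give convergence of the means, so the same holds for $\hat w^{\eps,s}$. Combining this with \eqref{unif} and \eqref{limit}, we obtain $\hat w^{\eps,0}\to\sigma w$ and therefore $u^\eps\to\sigma U$ in law. Since $u_1^\eps(0)$ is bounded in $L^p(\mathbb P)$, the choice $t=\eps^{-2}$ gives
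$$t\,\E[u_t^\pm(0)]=\E\big[u_1^\eps(0)^\pm\big]\longrightarrow\sigma\,\mathsf c(D_A,D_B),$$
as claimed.
\end{proof}

\end{document}
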